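\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newenvironment{rmk}{\medskip\noindent{\bf Remark.}}{\hfill$\diamondsuit$\medskip}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\curl}{curl}
\def\RR{\mathbb R}
\def\CC{\mathbb C}
\def\ZZ{\mathbb Z}
\def\DD{\mathcal D}
\def\FF{\mathcal F}

\begin{document}

\title{Complete Ricci-Flat 4-Manifolds, Wu's Criterion,\\ and Hermitian Gravitational Instantons}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Complete Ricci-flat $4$-manifolds have been studied under the name of {\sf gravitational instantons} since the work of Hawking \cite{hawking}. The best understood are hyper-K\"ahler, but several of the oldest examples are not. The Riemannian Kerr metrics (including Schwarzschild) and the Taub-bolt metric are instead {\em conformally} K\"ahler. So are the Taub-NUT and Eguchi-Hanson metrics when their orientations are reversed, and so, as Aksteiner and Andersson \cite{akan} discovered, are the metrics of Chen and Teo \cite{chenteo}. We will call these, with all their rescalings, the {\sf five Hermitian families}. Eguchi-Hanson is asymptotically locally Euclidean (ALE), and the other four are asymptotically locally flat (ALF).

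Biquard and Gauduchon \cite{bg} proved that these four families exhaust the toric, Hermitian, non-K\"ahler ALF instantons. Mingyang Li \cite{li} then reached the same list assuming, in place of the toric and ALF conditions, only $L^2$ curvature and non-Euclidean volume growth. In the ALE case, uniqueness of Eguchi-Hanson among Hermitian non-K\"ahler metrics was known when the group at infinity lies in $\mathbf{SU}(2)$ \cite{liale} or the metric is toric \cite{al}. Non-Hermitian instantons also exist in abundance \cite{lisun}, so one wants an open condition that singles out the five families.

A candidate is {\sf Wu's criterion} $\det W^+>0$. If $\lambda_1\geq\lambda_2\geq\lambda_3$ are the eigenvalues of the self-dual Weyl curvature $W^+:\Lambda^+\to\Lambda^+$, it says that $\lambda_2<0$. Wu \cite{wu} and LeBrun \cite{lebdet} showed that it forces a compact simply connected Einstein $4$-manifold to be conformally K\"ahler. Biquard, Gauduchon, and LeBrun \cite{bgl} carried LeBrun's argument over to ALF spaces. They proved that a Ricci-flat metric which is close to a member of one of the four ALF families, in a weighted $C^3$ norm that makes the difference decay like $r^{-1}$, is again Hermitian; an infinitesimal version appears in \cite{aa}. Recently, Catino and Dameno \cite{cd} showed that $\lambda_2<\lambda_1$ suffices in the compact case. They also treated complete Ricci-flat metrics with $\lambda_2\leq\kappa\lambda_1$ for a constant $\kappa<1$, under conditions on volume growth and curvature decay that cover all metrics with $L^2$ curvature. By a theorem of Ozuch \cite{ozuch}, the curvature is in $L^2$ exactly when $b_2<\infty$.

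All of these non-compact results assume some control at infinity, and Ricci-flat $4$-manifolds of infinite topological type do exist \cite{krwy}. Our first main result needs no such control.

\begin{main}
Let $(M,h)$ be a complete, simply connected, oriented Ricci-flat $4$-manifold with $W^+\not\equiv0$. If $\det W^+\geq0$, or more generally if $\lambda_2\leq\frac25\lambda_1$ everywhere, then $(M,h)$ belongs to one of the five Hermitian families.
\end{main}

Conversely, all five families satisfy $\det W^+>0$, so they are precisely the complete simply connected Ricci-flat $4$-manifolds obeying Wu's criterion. In \S\ref{wu} we show that the hypothesis makes $h$ Hermitian. What remains is the following classification, which removes the $L^2$ assumption from Li's theorem and settles the ALE case.

\begin{main}
Every complete Ricci-flat Hermitian surface $(M,h,J)$ with $W^+\not\equiv0$ belongs to one of the five Hermitian families. In particular, if it is ALE, it is the reverse-oriented Eguchi-Hanson space.
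\end{main}

The proof occupies \S\S\ref{flow}--\ref{inst}. It quotes Li's theorem once, after $L^2$ curvature and cubic volume growth have been established. We then return to the perturbation theorem of \cite{bgl}, and remove both the derivatives and the decay from its hypothesis.

\begin{main}
Let $(M,h_0)$ be a Kerr, Chen-Teo, Taub-bolt, or reverse-oriented Taub-NUT instanton. There is an $\varepsilon>0$ such that every Ricci-flat metric $h$ with $(1-\varepsilon)h_0\leq h\leq(1+\varepsilon)h_0$ belongs to the same family as $h_0$.
\end{main}

This is proved in \S\ref{rigid}. For Taub-NUT, it also follows from the global uniqueness theorem of Li and Zhang \cite{lz}. Finally, it is natural to hope that Theorem A holds under the compact-case hypothesis $\lambda_2<\lambda_1$ of \cite{cd}. In \S\ref{periodic} we show that it does not.

\begin{main}
There is a complete oriented Ricci-flat $4$-manifold with $L^2$ curvature which satisfies $\lambda_2<\lambda_1$ everywhere, but is not locally conformally K\"ahler.
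\end{main}

We do not claim that the constant $\frac25$ is optimal. When $b_2(M)<\infty$, combining Theorem B with \cite{cd,ozuch} allows it to be replaced by any $\kappa<1$. The case of $\frac25<\kappa<1$ and $b_2(M)=\infty$ is left open.

\section{Wu's Criterion on Complete Manifolds}\label{wu}

All manifolds are connected. Unless otherwise indicated, metric operations refer to the Ricci-flat metric $h$, and $\Delta=\dv\nabla$. We identify vector fields with $1$-forms.

The arguments of \cite{lebdet,bgl,cd} use a vector field with non-negative divergence whose flux at infinity must then be estimated. We will look for a field of different homogeneity, to which the following lemma applies.

\begin{lem}\label{liou}
Let $X$ be a locally bounded vector field on a complete Ricci-flat $4$-manifold. Suppose that its weak divergence is a locally integrable function $\FF\geq0$, and that $|X|\leq C\FF^{3/4}$. Then $\FF=0$.
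\end{lem}

\begin{proof}
Let $\phi$ be a cut-off equal to $1$ on $B_R$, supported in $B_{2R}$, with $|\nabla\phi|\leq2/R$. Bishop's inequality bounds $\int|\nabla\phi|^4$ independently of $R$, so
\[
\int\phi^4\FF\leq4\int\phi^3|\nabla\phi||X|\leq C'\Big(\int_{B_{2R}-B_R}\phi^4\FF\Big)^{3/4}.
\]
This first shows that $\FF\in L^1$, and then that the right side tends to $0$.
\end{proof}

We next recall Derdzi\'nski's structure equations \cite{derd}. On the open set $\Omega$ where the $\lambda_i$ are distinct, choose local eigenforms $\omega_i$ with $|\omega_i|^2=2$. Write $\nabla\omega_1=a_3\otimes\omega_2-a_2\otimes\omega_3$, and define $A_3$ by $A_3\wedge\omega_1=a_3\wedge\omega_2$, or equivalently $A_3\wedge\omega_2=-a_3\wedge\omega_1$. These formulas and the next two are to be permuted cyclically. The $1$-forms $A_i$ do not depend on the signs of the $\omega_i$, and satisfy $|A_i|=|a_i|$ and $d\omega_1=(A_2+A_3)\wedge\omega_1$. Moreover,
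\begin{align}
d\lambda_1&=-(\lambda_1-\lambda_2)A_3-(\lambda_1-\lambda_3)A_2,\label{bianchi}\\
\dv(A_2+A_3)&=2\langle A_2,A_3\rangle+2\lambda_1.\label{weitz}
\end{align}
The first equation is the Bianchi identity $d^\nabla W^+=0$. The second is the Weitzenb\"ock formula $\langle(d+d^*)^2\omega_1,\omega_1\rangle=|\nabla\omega_1|^2-4\lambda_1$, whose left side is $2|A_2+A_3|^2-2\dv(A_2+A_3)$. Now set
\begin{gather*}
\lambda=\lambda_1,\qquad\sigma=\frac{\lambda_2-\lambda_3}{3\lambda},\qquad c=1-\sigma^2,\\
\ell=\tfrac13d\log\lambda,\qquad e=\tfrac12(A_2-A_3),\qquad\DD=\dv+2\langle\ell,\cdot\,\rangle.
\end{gather*}

\begin{lem}\label{ident}
On $\Omega$, we have
\begin{align}
\DD(\sigma e)&=-c|e|^2-3\lambda\sigma^2,\label{I}\\
\DD\ell&=|\ell|^2+2c|e|^2-\lambda(1-3\sigma^2),\label{II}\\
\DD(d\sigma)&=\sigma^{-1}|d\sigma+ce|^2-8\sigma c|e|^2+9\lambda\sigma c.\label{III}
\end{align}
\end{lem}

\begin{proof}
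Put $S=A_2+A_3$ and $P=d\sigma+ce$. Since $\lambda-\lambda_2=\frac32\lambda(1-\sigma)$ and $\lambda-\lambda_3=\frac32\lambda(1+\sigma)$, the equations \eqref{bianchi} become
\[
S=-2\ell-2\sigma e,\qquad P=-2\sigma(A_1+\ell),
\]
while the equations \eqref{weitz} become
\begin{gather*}
\dv e=2\langle A_1,e\rangle-3\lambda\sigma,\qquad\dv S=\tfrac12|S|^2-2|e|^2+2\lambda,\\
\dv A_1=\langle A_1,S\rangle-\tfrac14|S|^2+|e|^2-2\lambda.
\end{gather*}
The first gives $\DD e=-\sigma^{-1}\langle P,e\rangle-3\lambda\sigma$, and hence \eqref{I}. The second gives $\DD S=2\lambda-2|\ell|^2-2c|e|^2$, and hence \eqref{II}. The third then gives $\DD(A_1+\ell)=\langle P,e\rangle+3c|e|^2-3\lambda c$. Applying $\DD$ to $d\sigma=-2\sigma(A_1+\ell)-ce$ yields \eqref{III}.
\end{proof}

Equation \eqref{I} is essentially the identity behind \cite{lebdet,cd}. Combining it with the other two gives the field we need.

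\begin{prop}\label{pinch}
A complete oriented Ricci-flat $4$-manifold with $\lambda_2\leq\frac25\lambda_1$ satisfies $\lambda_2\equiv\lambda_3$.
\end{prop}

\begin{proof}
By hypothesis, $\Omega=\{\lambda_2>\lambda_3\}$, and $0<\sigma\leq\frac35$ on $\Omega$. Write $T=d\sigma$ and $L=\sigma\ell$, and set
\[
X=\lambda\sigma^2\big(T+\tfrac53L-5e\big),\qquad\FF=\dv X .
\]
Since $\dv(\lambda\phi)=\lambda(\DD\phi+\langle\ell,\phi\rangle)$, Lemma \ref{ident} gives
\begin{align*}
\frac{\FF}{\lambda\sigma}={}&3|T|^2+6\langle T,L\rangle+\tfrac{10}3|L|^2+(2c-5)\langle T,e\rangle-5\langle L,e\rangle\\
&+\tfrac13(17c^2+c)|e|^2+(\tfrac{67}3-4\sigma^2)\lambda\sigma^2\\
={}&3\big|T+L+\tfrac{2c-5}6e\big|^2+\tfrac13|L-3ce|^2\\
&+\big(\tfrac73c^2+2c-\tfrac{25}{12}\big)|e|^2+(\tfrac{67}3-4\sigma^2)\lambda\sigma^2 .
\end{align*}
As $c\geq\frac{16}{25}$, the last coefficient of $|e|^2$ exceeds $\frac17$. Hence $|X|^2\leq C\lambda\sigma^3\FF$ and $(\lambda\sigma^3)^2\leq\lambda^2\sigma^3\leq\FF$. Thus $\FF>0$ and $|X|\leq C\FF^{3/4}$ on $\Omega$.

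Extend $X$ and $\FF$ by zero. We must check that $\dv X=\FF$ weakly on $M$. The gaps $\lambda_1-\lambda_2$ and $\lambda_1-\lambda_3$ are comparable to $|W^+|$, so \eqref{bianchi} and the diagonal form of $W^+$ give $|X|\leq C\sigma^2|\nabla W^+|$. The Weitzenb\"ock formula for $W^+$ and the refined Kato inequality $|\nabla|W^+||^2\leq\frac35|\nabla W^+|^2$ of \cite{gl} give
\[
\Delta\sqrt{|W^+|^2+\delta}\geq\frac{\frac25|\nabla W^+|^2-C|W^+|^3}{\sqrt{|W^+|^2+\delta}}\qquad(\delta>0).
\]
Hence $|\nabla W^+|^2/|W^+|$ is integrable over bounded subsets of $\Omega$. Let $\chi_\delta=\chi((\lambda_2-\lambda_3)/\delta)$, where $\chi$ increases from $0$ on $[0,1]$ to $1$ on $[2,\infty)$. Then $|X||\nabla\chi_\delta|\leq C|\nabla W^+|^2/|W^+|$, and the left side vanishes unless $\delta\leq\lambda_2-\lambda_3\leq2\delta$. It therefore tends to $0$ in $L^1_{loc}$, and the claim follows by letting $\delta\to0$ in $\dv(\chi_\delta X)$. Lemma \ref{liou} now shows that $\Omega$ is empty.
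\end{proof}

We will use the following result of Derdzi\'nski \cite[Proposition 5]{derd}. Suppose that $W^+\not\equiv0$ has a repeated eigenvalue at each point of an oriented Einstein $4$-manifold. Then $W^+$ vanishes nowhere. If $u^3$ is its simple eigenvalue, then $g=u^2h$ is locally an extremal K\"ahler metric of scalar curvature $6u$, whose K\"ahler form is the corresponding eigenform. By the Riemannian Goldberg-Sachs theorem \cite{ag}, this applies to every Einstein Hermitian surface with $W^+\not\equiv0$, and $g$ is then K\"ahler for the given complex structure.

\begin{lem}\label{sign}
If $h$ is complete and Ricci-flat in this situation, then $u>0$.
\end{lem}

\begin{proof}
The Yamabe equation gives $\Delta u=-u^4$. If $u<0$, then $v=-u$ satisfies $\dv(v^2\nabla v)=2v|\nabla v|^2+v^6$, which contradicts Lemma \ref{liou}.
\end{proof}

\section{The Extremal Flow}\label{flow}

In this section and the next, $(M,h,J)$ is a complete Ricci-flat Hermitian surface with $W^+\not\equiv0$. Thus $g=u^2h$ is K\"ahler, $u>0$, and $\Delta u=-u^4$. Set
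\[
f=1/u,\qquad\xi=J\nabla f .
\]
Since $g$ is extremal, $\xi$ is a holomorphic Killing field for both $g$ and $h$. It has Hamiltonian $\pm u$, so $f$ is a Morse-Bott function. Our goal is to prove that $f$ is proper.

\begin{lem}\label{basic}
For each $s$ there is an $R$ such that every ball of radius $R$ contains a point where $f>s$. Moreover, the vector field $\nabla f$ is complete.
\end{lem}

\begin{proof}
Testing $\Delta u=-u^4$ against $\phi^2/u$ gives $\int u^3\phi^2\leq\int|\nabla\phi|^2$. By volume doubling, $\inf_{B(x,R)}u^3\leq CR^{-2}$, which is the first claim.

Let $r$ be the distance from a base point. Since $u$ is superharmonic and $r^{-2}$ is subharmonic for $r>0$, we have $f\leq C(1+r)^2$. Since $f$ is positive and subharmonic, Caccioppoli's inequality bounds the average of $|\xi|^2=|\nabla f|^2$ over $B_R$ by $CR^2$ for $R\geq1$. But $|\xi|^2$ is subharmonic, so the mean value inequality \cite{ls} gives $|\nabla f|\leq C(1+r)$.
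\end{proof}

Thus $\nabla f$ and $\xi$ generate a holomorphic action of $\CC$. Let $\varphi_t$ be the flow of $\nabla f$, whose orbits we call {\sf trajectories}. Because $\dv(u^2\nabla f)=u^4$, the volume form $\nu=u^2d\mathrm{vol}_h$ satisfies
\[
\varphi_t^*\nu=e^{w_t}\nu,\qquad w_t=\int_0^tu^2\circ\varphi_s\,ds .
\]
We regard $\nu$ as a Hermitian metric on the anticanonical bundle. Its curvature is $F=\rho_g+2i\partial\bar\partial\log u$, whose positivity was discovered by LeBrun \cite{lebcx}. Indeed, Ricci-flatness of $h$ says that $\mathrm{Ric}_g+2u^{-1}\Hess_gu=(u+|d\log u|_g^2)g$. Identifying $(1,1)$-forms with Hermitian tensors, we obtain
\begin{equation}\label{F}
F=u^3h+\mu,\qquad\mu=u^2\big(|\xi|^2h-df^2-(d^cf)^2\big)\geq0 .
\end{equation}
Up to sign, $\mu$ is the contraction of $\nu$ with $\nabla f$ and $\xi$. So it annihilates these fields, and $\varphi_t^*\mu=e^{w_t}\mu$.

A {\sf transversal} will mean a small holomorphic disk $D$, with coordinate $\zeta$, that is transverse to the $\CC$-orbits. Write $\varphi_t^*\mu=m(\zeta,t)|d\zeta|^2$ on $D$. In the local holomorphic coordinates provided by $D\times\CC\to M$, the function $m$ is the density of $\nu$, and $F=-i\partial\bar\partial\log m$. Hence
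\begin{equation}\label{mineq}
\partial_t\log m=u^2,\qquad-\Delta_\zeta\log m\geq2m .
\end{equation}
We may also use $f$ instead of $t$ as a coordinate. With $V=|\xi|^{-2}$ and $\eta=Vd^cf$, we then have
\begin{equation}\label{ansatz}
V=f^2\partial_f\log m,\qquad h=Vdf^2+V^{-1}\eta^2+f^4m_f|d\zeta|^2 .
\end{equation}
Taking the trace of \eqref{F} shows that $v=\log(f^2m)$ is $h$-harmonic. In the coordinates \eqref{ansatz}, this is the well-known \cite{tod,bg} Toda equation
\begin{equation}\label{toda}
\Delta_\zeta v+(e^v)_{ff}=0 .
\end{equation}

Let $\mu_\infty=\lim_{t\to\infty}\varphi_t^*\mu\geq\mu$, which a priori may be infinite, and write $\mu_\infty=m_\infty|d\zeta|^2$ on a transversal. Let $\mathsf L(\gamma)$ be the $\mu_\infty$-length of a curve $\gamma$. It is unchanged when $\gamma$ is slid along the trajectories.

\begin{lem}\label{Lp}
Near any point of a transversal, $m_\infty\in L^p$ for some $p>1$.
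\end{lem}

\begin{proof}
Take a test function $\chi\geq0$ with $|\Delta_\zeta\chi|\leq C\chi^{1/2}$. For $t\geq0$, $m$ is bounded below, so \eqref{mineq} gives $2\int\chi m\leq C\int\chi^{1/2}(1+m^{1/2})$. Thus $m_\infty\in L^1_{loc}$, and the increasing limit $\log m_\infty$ is superharmonic. Since $|\zeta|^{-2}$ is not locally integrable, every atom of $-\Delta_\zeta\log m_\infty$ is smaller than $4\pi$. The claim now follows from the Brezis-Merle inequality \cite{bm}: the logarithmic potential $\psi$ of a measure of mass less than $4\pi/p$ has $e^{\psi}\in L^p_{loc}$.
\end{proof}

For $s>\inf f$, let $M_s$ be the open set swept out by the non-constant trajectories that meet $f^{-1}(s)$.

\begin{lem}\label{kis}
The set $M-M_s$ is locally pluripolar. Consequently, every regular level set of $f$ is connected, and every local minimum of $f$ is a global minimum.
\end{lem}

\begin{proof}
Let $\phi$ be a potential for $F$ on a coordinate ball $B$. The function $\phi(x)-w_t(x)+s^{-2}t$ on $B\times\CC$, where $t$ is the real part of the second variable, is plurisubharmonic. Indeed, its $i\partial\bar\partial$ is the pull-back of $F$ by the action. Set $\Phi_s=\inf_t(s^{-2}t-w_t)$. By Kiselman's minimum principle \cite{kis}, $\phi+\Phi_s$ is plurisubharmonic or identically $-\infty$. Since $w_t$ is concave in $t$, we have $\Phi_s=0$ on $f^{-1}(s)$. As $M$ is connected, $\{\Phi_s=-\infty\}$ is therefore locally pluripolar.

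If $\inf f<s'<s<s''$, a trajectory lying in $\{f\geq s\}$ has $\Phi_{s'}=-\infty$, and one lying in $\{f\leq s\}$ has $\Phi_{s''}=-\infty$. This proves the first claim. It follows that $M_s$ is connected and dense. Finally, $M_s$ retracts onto $f^{-1}(s)$ when $s$ is regular, and the trajectories issuing from a locally minimal critical component fill an open set.
\end{proof}

Let $G$ be the closure of the flow of $\xi$ in the isometry group of $h$. It is either a torus or a copy of $\RR$ acting freely and properly. {\em Until the end of the proof of Proposition \ref{proper}, we assume that $G$ is a torus.}

Given $\inf f<s_0<s_3$, set $M^\circ=M_{s_0}\cap M_{s_3}$. For $s\in[s_0,s_3]$, let $\pi_s:M^\circ\to f^{-1}(s)$ be the projection along trajectories. Since $\int m_f\,df\leq m_\infty$, equation \eqref{ansatz} and the Cauchy-Schwarz inequality show that every curve $\gamma$ in $M^\circ$ satisfies
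\begin{equation}\label{length}
\int_{s_0}^{s_3}\mathrm{length}_{M/G}(\pi_s\gamma)\,ds\leq C\,\mathsf L(\gamma).
\end{equation}
This inequality lets us exploit the completeness of $h$.

\begin{lem}\label{noescape}
As $t\to+\infty$, a trajectory either converges to a critical point or has $f\to\infty$. As $t\to-\infty$, it either converges to a critical point or has $f\to\inf f$.
\end{lem}

\begin{proof}
Let $x$ be a non-critical point, and let $\inf f<s_0<s_1<f(x)<s_2<s_3$. As $f$ is Morse-Bott, it suffices to show that the part of the trajectory of $x$ in $f^{-1}[s_1,s_2]$ is bounded. Take a transversal $D\subset f^{-1}(s_1,s_2)$ centered at $x$, and let $D_\epsilon$ be its subdisk of radius $\epsilon$. By Lemma \ref{kis}, $E=D-M^\circ$ is closed and polar, so has Hausdorff dimension $0$.

By Lemma \ref{Lp} and H\"older's inequality,
\[
\int_{D_\epsilon}\frac{\sqrt{m_\infty}}{|\zeta-\zeta_0|}\leq C\epsilon^{1-1/p}\qquad(\zeta_0\in D_\epsilon).
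\]
Averaging over line segments therefore yields two facts. First, some radial segment $\gamma$ tending to $x$ avoids $E$ and has $\mathsf L(\gamma)<\infty$. Second, any two points of $D_\epsilon-E$ are joined in $D_\epsilon-E$ by a broken line with $\mathsf L\leq C\epsilon^{1-1/p}$.

By \eqref{length} and Sard's theorem, there are regular values $\sigma_1\in(s_0,s_1)$ and $\sigma_2\in(s_2,s_3)$ for which $\pi_{\sigma_i}\gamma$ converges in $M/G$. Near the two limit orbits, $u|\xi|$ is bounded below. There, the $M/G$-length of a curve in a level set is at most a constant times its $\mathsf L$-length. The second fact thus shows that $\pi_{\sigma_i}(D_{2\epsilon}-E)$ is bounded for small $\epsilon$. Fix such an $\epsilon$ with $\partial D_\epsilon\cap E=\emptyset$, and consider the open set
\[
\mathscr U=G\cdot\{\pi_s(y):y\in D_\epsilon-E,\ \sigma_1<s<\sigma_2\}\subset M^\circ .
\]

We claim that $M^\circ\cap\partial\mathscr U$ is bounded. Suppose that $z_k=g_k\pi_{s_k}(y_k)\in\mathscr U$ tends to $z\in M^\circ\cap\partial\mathscr U$. We may assume that $(g_k,s_k,y_k)\to(g_\infty,s,y)$. Then $y=\lim\pi_{f(y_k)}(g_k^{-1}z_k)=\pi_{f(y)}(g_\infty^{-1}z)$ lies in $M^\circ$, and $z=g_\infty\pi_s(y)$. As $z\notin\mathscr U$, either $y\in\partial D_\epsilon$ or $s\in\{\sigma_1,\sigma_2\}$. Both possibilities confine $z$ to a bounded set.

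By Lemma \ref{basic}, there is an $R$ such that every ball $B(z,R)$ meets $\{f>\sigma_2\}$. The set $B(z,R)\cap M^\circ$ is connected and dense in the ball, so for $z\in\mathscr U$ it meets $\partial\mathscr U$. Hence $\mathscr U$ is bounded. The portion of the trajectory under discussion lies in its closure.
\end{proof}

At a critical point, $\Hess f$ has eigenvalues $a,a,b,b$, where $a$ and $b$ are the {\sf weights} of $\xi$. Since $\Delta f=u^2$ there,
\begin{equation}\label{weights}
a+b=u^2/2>0 .
\end{equation}
Thus a critical point is either a minimum or an isolated {\sf saddle} with $a>-b>0$. The stable and unstable sets of a saddle are holomorphic curves, each consisting of the saddle and one $\CC$-orbit.

\begin{lem}\label{saddle}
No trajectory joins two saddles, and the critical values of $f$ are bounded above.
\end{lem}

\begin{proof}
A trajectory joining two saddles lies on an invariant holomorphic sphere $C$. The weights are $(a,b)$ at the lower end and $(a',-a)$ at the upper end, where $b-a'=a\,C\cdot C$. Hence $(a+b)-(a'-a)\in a\ZZ$. But \eqref{weights} gives $0<a'-a<a+b<a$, a contradiction.

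If $\xi$ is periodic, the weights lie in a discrete subgroup of $\RR$, and \eqref{weights} bounds $u$ below at the critical points. Otherwise, if $\xi$ has a zero, then $G\subset\mathbf U(2)$ is a $2$-torus. The unstable curve of each saddle is then fixed by a circle in $G$, and by Lemma \ref{noescape} it meets all higher level sets. But a regular level set is a connected $3$-manifold of cohomogeneity one, so has at most two singular orbits. There are thus at most two saddles, and all minima lie at the level $\inf f$.
\end{proof}

Fix $f_1>\inf f$ larger than all critical values, and set $Y=f^{-1}(f_1)$ and $\eta_1=\eta|_Y$. By Lemma \ref{noescape}, the flow identifies $\{f\geq f_1\}$ with $Y\times[f_1,\infty)$. In terms of $y=\log f$, equation \eqref{toda} reads
\begin{equation}\label{cyl}
\Delta_\zeta\log m+m_{yy}+3m_y+2m=0 .
\end{equation}

\begin{prop}\label{proper}
The function $f$ is proper, and $G$ is a torus. The tensor $\mu_\infty$ is a smooth metric of curvature $1$ transverse to the $\xi$-orbits in $Y$, and $m\to m_\infty$ smoothly as $y\to\infty$.
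\end{prop}

\begin{proof}
Translating \eqref{cyl} in $y$ and using monotone convergence, we get $\Delta_\zeta\log m_\infty+2m_\infty=0$ as distributions. By Lemma \ref{Lp}, $\log m_\infty$ is then in $W^{2,p}_{loc}$, so is continuous and hence smooth. By Dini's theorem, $m\to m_\infty$ locally uniformly. Thus \eqref{cyl} is a uniformly elliptic divergence-form equation for $\log m$. The De Giorgi-Nash and Schauder estimates give smooth convergence of its translates.

Give $Y$ the $G$-invariant metric $k=\mu_\infty+\eta_1^2$. If $\gamma$ has finite $k$-length, then by \eqref{length} some $\pi_s\gamma$ has compact closure, and hence so does $\gamma$. Thus $k$ is complete. A shortest geodesic between two $G$-orbits is orthogonal to $\xi$. As the transverse curvature is $1$, it reaches a focal point of its initial $\xi$-orbit at distance $\pi$, so has length at most $\pi$. Since $Y$ is connected, it is therefore compact. By Lemma \ref{basic}, $\{f\leq f_1\}$ lies within bounded distance of $Y$. This proves that $f$ is proper.

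Finally, suppose that $G\cong\RR$. What we have just proved applies to $M/\ZZ$, where $\xi$ is periodic. So $f$ attains its minimum and $\xi$ has a zero, although $G$ acts freely. This case therefore does not occur.
\end{proof}

\section{Gravitational Instantons}\label{inst}

We can now read off the geometry at infinity. By \eqref{ansatz} and \eqref{cyl}, the positive function $P=V/f=\partial_y\log m$ satisfies
\begin{equation}\label{lin}
\Delta_\zeta P+(\partial_y^2+3\partial_y+2)(mP)=0 .
\end{equation}
Let $dA$ be the area form of $|d\zeta|^2$. Integrating \eqref{lin} over $Y$ gives
\[
\mathcal A(f):=\int_Y\eta_1\wedge Vm\,dA=\alpha+\beta/f
\]
for constants $\alpha$ and $\beta$. Here $\alpha\geq0$, and $\beta>0$ if $\alpha=0$. The coefficients of \eqref{lin} converge smoothly, so the Harnack and Schauder estimates show that
\begin{equation}\label{V}
V\asymp\alpha+\beta/f,\qquad|\partial^jV|\leq C_jV,
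\end{equation}
where derivatives are taken in $(\zeta,y)$. Since $g$ is K\"ahler, we also have \cite{lebsd}
\begin{equation}\label{deta}
d\eta=f^2(Vm)_f\,dA-df\wedge d^c_\zeta V .
\end{equation}

\begin{prop}\label{alf}
If $\alpha>0$, then $(M,h)$ has $L^2$ curvature and cubic volume growth.
\end{prop}

\begin{proof}
By \eqref{ansatz}, $h=f^2V\big(dy^2+m|d\zeta|^2+(\eta/fV)^2\big)$. By \eqref{V} and \eqref{deta}, the metric in parentheses has bounded curvature, and the derivatives of $\log(f^2V)$ are bounded. Hence the curvature of $h$ is $O(f^{-2})$. Since $V\asymp1$, the function $f$ is comparable to the distance from a base point, and the volume form is comparable to $f^2df\wedge d\mathrm{vol}_k$.
\end{proof}

The case $\alpha=0$ is handled by counting weights.

\begin{lem}\label{bolt}
If $\alpha=0$, then $\xi$ is periodic, and the critical set of $f$ is a single complex curve on which $f$ is minimal.
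\end{lem}

\begin{proof}
By \eqref{deta}, $\int_Y\eta_1\wedge d\eta_1=-\beta\neq0$. Solving a Poisson equation on $(Y,k)$ gives a $\xi$-invariant function $\phi$ such that $\eta'=\eta_1+d^c\phi$ satisfies $d\eta'=\mathrm{const}\cdot\mu_\infty\neq0$. Then $(Y,\mu_\infty+\eta'^2)$ is covered by a Berger sphere, and $\xi$ lifts to a multiple of the Hopf field. Thus $\xi$ is periodic, and $\Sigma=Y/S^1$ is a closed oriented $2$-orbifold of curvature $1$.

Rescale the weights to be the integer weights of the effective circle action. By \eqref{weights}, $u$ is a fixed multiple of $\sqrt{a+b}$ at each critical point. The minimum set of $f$ is connected, by Lemma \ref{kis}. If it is a curve, its weights are $(1,0)$. A saddle would then have a smaller positive integer value of $a+b$, so there are none, and we are done.

Suppose instead that the minimum is a point, with coprime weights $p\leq q$, and set $n=p+q$. Let the saddles have weights $(a_i,-b_i)$, so that $0<a_i-b_i<n$. Up to a constant factor, $\mathcal A$ is the area of the symplectic quotient of $(M,g)$ at level $u=1/f$. The Duistermaat-Heckman formula \cite{dh} expresses this area as a positive multiple of $\sum(u_j-u)/ab$, summed over the fixed points, where $u_j$ is the value of $u$ and $(a,b)$ are the weights. So $\alpha=0$ means that
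\begin{equation}\label{DH}
\frac{\sqrt{p+q}}{pq}=\sum_i\frac{\sqrt{a_i-b_i}}{a_ib_i}.
\end{equation}
By Lemma \ref{saddle}, the stable curve of each saddle issues from the minimum. Its isotropy has order $b_i$. Thus, if $b_i>1$, it is the coordinate axis of weight $b_i\in\{p,q\}$ at the minimum.

Let $N$ be the number of saddles with $b_i=1$. Each has $2\leq a_i\leq n$, so contributes at least $\sqrt{n-1}/n$ to \eqref{DH}. Hence
\[
Npq\sqrt{n-1}\leq n^{3/2}.
\]
If $p\geq2$, then $n\geq5$ and $pq\geq2(n-2)$, so $N=0$. If $p=1<q$, then $N\leq(3/2)^{3/2}<2$. If $p=q=1$, then $N\leq2$.

In every case, there are therefore at most two saddles: a possible first one with $b_1=p$, and a possible second one with $b_2=q$. Let $n_1$ be $a_1$ if the first is present and $p$ if it is not, and define $n_2$ similarly. Then $\Sigma$ has at most two cone points, of orders $n_1$ and $n_2$. Since $\Sigma$ has constant curvature, $n_1=n_2$. There are three cases.
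\begin{itemize}
\item With no saddle, the right side of \eqref{DH} is $0$.
\item With one saddle, its weights must be $(q,-p)$, and the right side is $\sqrt{q-p}/pq$.
\item With two saddles, $a_1=a_2=a$ satisfies $q<a<q+2p$. Also $a\equiv q\bmod p$, by comparing normal weights along the first stable curve. So $a=p+q$, and the right side is $(p^{3/2}+q^{3/2})/(pq(p+q))$.
\end{itemize}
Each of these values is less than $\sqrt{p+q}/pq$, contradicting \eqref{DH}.
\end{proof}

\begin{prop}\label{eh}
If $\alpha=0$, then $(M,h)$ is the reverse-oriented Eguchi-Hanson space.
\end{prop}

\begin{proof}
Let $f_0=\min f$. By Lemma \ref{bolt}, the circle acts freely on $\{f>f_0\}$, with quotient $\Sigma\times(f_0,\infty)$, where $(\Sigma,\mu_\infty)$ is the unit sphere. Both $e^v=f^2m$ and $e^{v_*}=(f^2-f_0^2)m_\infty$ solve \eqref{toda}. Kato's inequality gives $\partial_f^2|e^v-e^{v_*}|\geq-\Delta_\zeta|v-v_*|$ as distributions, so
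\[
\mathcal N(f)=\int_\Sigma|e^v-e^{v_*}|\,dA
\]
is convex. It tends to $0$ as $f\to f_0$, because $\mu$ vanishes along the critical curve. It is also bounded, since \eqref{V} gives $\partial_y\log m=O(f^{-2})$. Hence $\mathcal N\equiv0$.

By \eqref{ansatz} and \eqref{deta}, we now have $V=2f_0^2f/(f^2-f_0^2)$ and $d\eta=-2f_0^2\mu_\infty$. By \eqref{weights}, $\xi$ has period $4\pi f_0^2$. Setting $f=f_0\varrho^2$ and $\eta=2f_0^2\vartheta$, we find
\[
h=8f_0^3\Big[\frac{d\varrho^2}{1-\varrho^{-4}}+\frac{\varrho^2}4\big((1-\varrho^{-4})\vartheta^2+\mu_\infty\big)\Big],
\]
where $\vartheta$ has period $2\pi$ and $d\vartheta=-\mu_\infty$. This is the Eguchi-Hanson metric, with the orientation for which $W^+\neq0$.
\end{proof}

For $\alpha>0$ we appeal to the following result, which builds on \cite{bg}.

\begin{thm}[Li \cite{li}]\label{lithm}
A complete non-compact Ricci-flat Hermitian surface with $W^+\not\equiv0$, with $L^2$ curvature, and with non-Euclidean volume growth is a Kerr, Chen-Teo, Taub-bolt, or reverse-oriented Taub-NUT instanton.
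\end{thm}

\begin{proof}[Proof of Theorem B]
If $\alpha>0$, apply Proposition \ref{alf} and Theorem \ref{lithm}. If $\alpha=0$, apply Proposition \ref{eh}.
\end{proof}

\begin{proof}[Proof of Theorem A]
The condition $\det W^+\geq0$ implies $\lambda_2\leq0$. In any case, $\lambda_2\equiv\lambda_3$ by Proposition \ref{pinch}. By Derdzi\'nski's theorem, $W^+$ vanishes nowhere and $h$ is locally conformally K\"ahler. As $M$ is simply connected, the complex structure is globally defined, and Theorem B applies.
\end{proof}

\begin{rmk}
If $M$ is not assumed to be simply connected, Theorem A applies to its universal cover. The deck group preserves $f$, and so acts freely on the minimum set of $f$, which is a point or a $2$-sphere. Thus $\pi_1(M)$ has order at most $2$.
\end{rmk}

\section{Rigidity Results}\label{rigid}

A metric that is merely $C^0$-close to $h_0$ could a priori have curvature far larger than that of $h_0$ near infinity. Wu's criterion nevertheless persists, because the linearized equation has only one mode in the relevant range of decay rates.

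On flat $\RR^3\times\RR$, with coordinates $(x,t)$ and $r=|x|$, we identify a self-dual Weyl tensor with a $t$-dependent trace-free symmetric tensor $W$ on $\RR^3$. The equation $\delta W^+=0$ then says that each row of $W$ satisfies $\dv W=0$ and $\partial_tW=\pm\curl W$.

\begin{lem}\label{mode}
A solution on $\{r>0\}$ with $|W|\leq C(r^{-3/2}+r^{-7/2})$ is a constant multiple of $\Hess(1/r)$.
\end{lem}

\begin{proof}
The field $E=W(x,\cdot)$ satisfies $\dv E=0$ and $\partial_tE=\pm\curl E$. Hence $\phi=W(x,x)$ is harmonic in $(x,t)$, and the flux of $E$ through the spheres $r=\mathrm{const}$ is independent of $r$ and $t$. After subtracting a multiple of $\Hess(1/r)$, we may assume that $\phi$ has mean zero on these spheres.

Let $\phi_l(r,t)$ be the coefficient in $\phi$ of a spherical harmonic of degree $l\geq1$. Then $r^{-l}\phi_l$ defines a harmonic function on $(\RR^{2l+3}-0)\times\RR$. It is $o(1+r^{-2l-1})$, uniformly in $t$, both as $r\to0$ and as $r\to\infty$. By the maximum principle it vanishes, so $\phi=0$.

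Thus $E$ is tangent to the spheres, and is closed and co-closed on each of them. So $E=0$. Then $W$ is tangential, trace-free, and divergence-free on each sphere. Since $S^2$ has no holomorphic quadratic differentials, $W=0$.
\end{proof}

Now let $h_0$ be as in Theorem C. We recall its asymptotics from \cite{bg,bgl}. The end carries a radial function $\varrho\geq R_0$, and the eigenvalues of $W^+_{h_0}$ are $(c_0+o(1))\varrho^{-3}(2,-1,-1)$ with $c_0>0$. For Kerr and Chen-Teo, the universal cover of the end is asymptotic to $\RR^3\times\RR$. For Taub-NUT and Taub-bolt, the end is asymptotic to a circle bundle, with fibers of constant length, over the exterior of a ball in $\RR^3$. In this case we unwrap the fibers over contractible regions of the base.

\begin{proof}[Proof of Theorem C]
Let $h_i$ be Ricci-flat metrics with $\sup_M|h_i-h_0|_{h_0}\to0$. It suffices to show that $\det W^+_{h_i}>0$ for large $i$. Theorem A then applies, and the five families are distinguished by the topology of $M$.

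We first record what elliptic regularity gives. If Ricci-flat metrics converge in $C^0$ to a smooth metric on a ball, then by Anderson's $\epsilon$-regularity theorem \cite{and} they subconverge smoothly in local harmonic coordinates. The coordinate changes are uniformly bi-Lipschitz and subconverge to isometries, uniformly and in $W^{1,p}$ for all $p<\infty$. Applying this on $M$ and on the rescaled, unwrapped end gives three facts.
\begin{itemize}
\item[(a)] The eigenvalues of $W^+_{h_i}$ converge to those of $W^+_{h_0}$ uniformly on compact sets.
\item[(b)] For large $i$, we have $|W^+_{h_i}|=O(\varrho^{-2})$.
\item[(c)] Let $R_i\to\infty$. If constant multiples of the self-dual Weyl tensors of $R_i^{-2}h_i$ are locally bounded on $\{r>0\}$, where $r=\varrho/R_i$, then they subconverge in $L^p_{loc}$ to a solution of the flat equation. The eigenvalues converge locally uniformly.
\end{itemize}
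In the circle bundle case, the local limits in (c) are independent of $t$, and so patch together over $\RR^3-0$.

Call $R\geq R_0$ {\sf good} for $h_i$ if there is a $c>0$ such that all three ratios $\lambda_j(h_i)/\lambda_j(h_0)$ lie in $[\frac9{10}c,\frac{11}{10}c]$ throughout $\{R\leq\varrho\leq2R\}$. By (a), it is enough to show that every $R$ is good when $i$ is large. If not, pass to a subsequence, and let $R_i$ be the infimum of the bad radii. By (a), $R_i\to\infty$.

Set $N_i(R)=\sup_{\varrho=R}|W^+_{h_i}|$. Since $\frac{11}9<\sqrt2$, chaining good annuli gives
\[
N_i(R)\leq C(R_i/R)^{7/2}N_i(R_i)\qquad(R_0\leq R\leq R_i).
\]
By (b), we can choose $R_i'$ to maximize $R^{3/2}N_i(R)$ over $R\geq R_i$. Rescale by $R_i'$, normalize the Weyl tensors to have supremum $1$ on $r=1$, and base the covers at points where this supremum is attained. By (c), we obtain a non-zero limit $W$ with $|W|\leq C(r^{-3/2}+r^{-7/2})$. Lemma \ref{mode} gives $W=c\Hess(1/r)$.

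If $R_i/R_i'\to0$ along a subsequence, then $|W|\leq r^{-3/2}$ for all $r>0$, which is impossible. So $R_i'/R_i$ is bounded. Since the radii below $R_i$ are good, $c>0$. But $\Hess(1/r)$ has eigenvalues $r^{-3}(2,-1,-1)$, so all radii in $[R_i,2R_i]$ are good for large $i$. This contradicts the choice of $R_i$.
\end{proof}

\section{A Periodic Example}\label{periodic}

The manifold in Theorem D is not new. It is the Riemannian version of the periodic black hole of Myers \cite{myers} and Korotkin-Nicolai \cite{kn}, with horizon and axis rods of equal length; see also \cite{krwy}. What we must show is that its top eigenvalue is simple.

In terms of Bessel functions, with sums over odd $n>0$, set
\[
U=-\frac4\pi\sum\frac{K_0(n\rho)}n\sin nz,\qquad\partial=\partial_\rho-i\partial_z,\qquad Q=\rho\,\partial U=X+iY .
\]
The metric is
\[
h=\rho e^Ud\tau^2+\rho e^{-U}d\phi^2+e^{2\nu}(d\rho^2+dz^2),\qquad4\rho\,\partial\nu=Q^2-1 .
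\]
For suitable periods of $\tau$ and $\phi$, it extends smoothly over $\rho=0$ to a complete Ricci-flat metric. The $\tau$- and $\phi$-circles collapse over alternate rods, which meet at the corners $z\in\pi\ZZ$. We take $z$ modulo $2\pi$.

As $\rho\to\infty$, $Q$ decays exponentially and $e^{2\nu}\asymp\rho^{-1/2}$. So the curvature is $O(\rho^{-3/2})$, the volume element is comparable to $\rho^{1/2}d\rho\,dz\,d\tau\,d\phi$, and the curvature is in $L^2$.

Since $h$ is static, $W^\pm$ have the same eigenvalues as $-N^{-1}\Hess N$ on a slice $\tau=\mathrm{const}$, where $N^2=\rho e^U$. For $\rho>0$, these are
\begin{equation}\label{spec}
\frac{e^{-2\nu}}{8\rho^2}\big(H+|\Psi|,\ H-|\Psi|,\ -2H\big),\qquad H=1-|Q|^2,\quad\Psi=2\rho\,\partial Q+Q-Q^3 .
\end{equation}
The last one is the sectional curvature of the $(\tau,\phi)$-plane. Using $U_{\rho\rho}+\rho^{-1}U_\rho+U_{zz}=0$, we find
\[
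\mathrm{Re}\,\Psi=4\rho X_\rho+X(1-X^2+3Y^2),\qquad\mathrm{Im}\,\Psi=4\rho Y_\rho-Y(1+3X^2-Y^2).
\]

By symmetry we may assume that $0\leq z\leq\pi/2$. Let $\epsilon(z)$ be the sign of $\sin z$. Poisson summation gives $Q=\frac12\int\epsilon(z')\,\partial_ze^{i\theta}\,dz'$, where $\theta=\arg(z-z'+i\rho)$ runs once over $(0,\pi)$. Every component of $Q$ is thus at most $\frac12\int_0^\pi|\sin(\theta-\theta_0)|\,d\theta=1$, so $H\geq0$. Explicitly, with $c(s)=s/\sqrt{s^2+\rho^2}$,
\begin{equation}\label{real}
X=c(z)+\sum_{j\geq1}(-1)^j\int_{j\pi-z}^{j\pi+z}c'(s)\,ds,\qquad Y=\sum_{j\in\ZZ}\frac{(-1)^j\rho}{\sqrt{\rho^2+(z-j\pi)^2}} .
\end{equation}
The maximum principle for $X_{\rho\rho}-\rho^{-1}X_\rho+X_{zz}=0$ shows that $X>0$ for $0<z<\pi$.

\begin{lem}\label{key}
If $\rho>0$ and $0<z\leq\pi/2$, then $X+\rho X_\rho<X^3$.
\end{lem}

\begin{proof}
First let $\rho\geq2$. We have
\[
-X-\rho X_\rho=\frac{4\rho}\pi\sum\big(n\rho K_0(n\rho)-K_1(n\rho)\big)\sin nz .
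\]
The standard bounds $K_0(x)\leq K_1(x)\leq(1+\frac1{2x})K_0(x)$ give $\frac38xK_0\leq xK_0-K_1\leq xK_0$ for $x\geq2$. Also, $e^xK_0(x)$ is decreasing, and $|\sin nz|\leq n\sin z$. So the sum is at least $\rho K_0(\rho)\sin z$ times $\frac38-\sum_{n\geq3}n^2e^{-2(n-1)}>0$, where $n$ is still odd.

Now let $\rho\leq2$. Since $c+\rho c_\rho=c^3$, replacing $c$ by $c^3$ in \eqref{real} gives $X+\rho X_\rho$. By convexity, $X^3\geq c(z)^3+3c(z)^2(X-c(z))$. Hence
\[
X+\rho X_\rho-X^3\leq\frac{3\rho^4}{z^2+\rho^2}\sum_{j\geq1}(-1)^jI_j,
\]
where
\[
I_j=\int_{j\pi-z}^{j\pi+z}\psi(s)\,ds,\qquad\psi(s)=\frac{s^2-z^2}{(s^2+\rho^2)^{5/2}} .
\]
The function $\psi$ decreases when $3s^2>2\rho^2+5z^2$, and in particular for $s\geq\pi$. Thus $I_2\geq I_3\geq\cdots$, and it remains to show that $I_1>I_2$. Monotonicity gives $\int_\pi^{\pi+z}\psi\geq\int_{2\pi-z}^{2\pi}\psi$. For the other halves,
\[
\int_{\pi-z}^\pi\psi\geq\frac{\pi^2z}{3(\pi^2+\rho^2)^{5/2}}>\frac{4\pi^2z}{(4\pi^2+\rho^2)^{5/2}}\geq\int_{2\pi}^{2\pi+z}\psi,
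\]
because $4\pi^2+\rho^2>3(\pi^2+\rho^2)$ and $3^{5/2}>12$.
\end{proof}

\begin{proof}[Proof of Theorem D]
We first show that $\Psi\neq0$ for $\rho>0$. If $0<z\leq\pi/2$, then $Y^2\leq1-X^2$ and Lemma \ref{key} give
\[
\mathrm{Re}\,\Psi\leq4(\rho X_\rho+X-X^3)<0 .
\]
On $z=0$, we have $X=0$ and $0<Y<1$. Dividing Lemma \ref{key} by $z$ and letting $z\to0$ shows that $\rho X_z$ is non-increasing in $\rho$ there. Since $(Y/\rho)_\rho=-X_z/\rho$, integrating from infinity gives $Y/\rho\leq X_z$. So $Y_\rho=Y/\rho-X_z\leq0$, and $\mathrm{Im}\,\Psi<0$. By \eqref{spec}, the top eigenvalue is therefore simple wherever $\rho>0$.

Next consider a point of an open rod. The eigenform belonging to the last eigenvalue in \eqref{spec} rotates with the normal direction of approach. The limit of this eigenvalue is therefore a double eigenvalue, and we need it to be negative. By \eqref{real}, as $\rho\to0$ with $0<z\leq\pi/2$ fixed,
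\[
X=1-\tfrac12s_2\rho^2+O(\rho^4),\qquad Y=s_1\rho+O(\rho^3),
\]
where the alternating series give $s_2>z^{-2}$ and $0\leq s_1<z^{-1}$. Thus $H/\rho^2\to s_2-s_1^2>0$, while $e^{2\nu}$ has a positive limit, as required.

By continuity, $\lambda_2=\lambda_3$ at the corners. Along $z=0$ we have $Y=1-\frac{2\log2}\pi\rho+O(\rho^3)$, so $H\asymp\rho$ and $e^{2\nu}\asymp\rho^{-1}$. Hence $W^+\neq0$ at the corners, and $\lambda_1>\lambda_2$ everywhere.

Finally, $0<|\Psi|<3H$ for large $\rho$. There, $W^+$ and $W^-$ each have three distinct eigenvalues, so $h$ is not locally conformally K\"ahler for either orientation.
\end{proof}

\end{document}
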